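\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage[hyphens]{url}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\V}{\mathrm{V}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
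\newcommand{\Perf}{\mathsf{Perf}}
\newcommand{\sslash}{/\!\!/}
\newcommand{\ideal}[1]{\langle #1\rangle}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\LSym}{LSym}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{A non-Noetherian Popescu theorem by slicing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient criterion for an arbitrary ring map $R\to\Lambda$ to be ind-smooth, in terms of any constructible stratification of $\Spec\Lambda$. In its general form the criterion contains Tang's slicing criterion and Popescu's theorem, and it extends the latter to a class of non-Noetherian rings. For $d\ge1$, we prove that a map is ind-$d$-smooth exactly when its cotangent complex has tor-amplitude in $[0,d]$. For $d=0$ nothing of this kind holds: even when the cotangent complex is flat, ind-smoothness cannot be tested on fibers, on local rings, or after a finite \'etale base change.
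\end{abstract}

\maketitle

\section{Introduction}

\subsection{Results}
A ring map $R\to\Lambda$ is \emph{ind-smooth} if $\Lambda$ is a filtered colimit of smooth $R$-algebras. Among Noetherian rings, these maps are recognized by Popescu's strengthening of the Artin approximation theorem:

\begin{theorem}[{\cite{popescu}}; {\cite[\texttt{07GC}]{stacks}}]\label{popescu}
Every regular map of Noetherian rings is ind-smooth.
\end{theorem}

Tang \cite{tang} raised the question of what, if anything, replaces this for general rings. He proved that a flat map $R\to\Lambda$ is ind-smooth once its base changes to $R[1/r]$ and $R/r$ are, for some $r\in R$ \cite[Theorem 1.2]{tang}. Because $r$ comes from the base, this says nothing when $R$ is a field, which is the hard case of Theorem \ref{popescu}. We show that one may slice by arbitrary elements of $\Lambda$. The simplest instance is the following.

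\begin{theorem}\label{thm-divisor}
Let $R\to\Lambda$ be a map of classical rings and $f\in\Lambda$ be a nonzerodivisor. If $\Lambda[1/f]$ and $\Lambda/f\Lambda$ are ind-smooth over $R$, then so is $\Lambda$.
\end{theorem}

Call $R\to\Lambda$ \emph{pointwise regular} if $\pi_i(\LL_{\Lambda/R}\otimes_\Lambda k(x))=0$ for all $i\ge1$ and all $x\in\Spec\Lambda$. For flat maps this is a condition on the fibers. For Noetherian rings it is equivalent to regularity \cite[Suppl\'ement, Th\'eor\`eme 30]{andre}. Thus the next result contains Theorem \ref{popescu}, which we do not use anywhere.

\begin{theorem}\label{thm-popescu}
Let $R\to\Lambda$ be a flat map of classical rings. Assume that the topological space $\Spec\Lambda$ is Noetherian, and that every local ring of $\Lambda$ has a finitely generated maximal ideal. Then $R\to\Lambda$ is ind-smooth if and only if it is pointwise regular.
\end{theorem}

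Both theorems come from one criterion, valid for all animated rings. A \emph{slice} of $\Lambda$ is an algebra $S^{-1}\Lambda/(f_1,\ldots,f_n)$, where $S$ is a multiplicative subset and the quotient is animated. Slices of ind-smooth algebras are usually singular, so they cannot be required to be ind-smooth. The right condition is that they can be approximated without creating new singularities.

\begin{definition}\label{def-tame}
A \emph{model} of an $R$-algebra $E$ is a compact $R$-algebra $C$ with a map to $E$. It is \emph{tight at $x\in\Spec E$} if
\[
\pi_i(\LL_{C/R}\otimes_Ck(x))\to\pi_i(\LL_{E/R}\otimes_Ek(x))
\]
is injective for all $i\ge1$, and \emph{tight} if this holds at every $x$. The $R$-algebra $E$ is \emph{tame} if every model of $E$ maps to a tight one.
\end{definition}

Tameness is intrinsic to the $R$-algebra $E$. For example, $E$ is tame if it is ind-smooth over some compact $R$-algebra, however singular (Lemma \ref{tight}).

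\begin{theorem}\label{main}
For a map $R\to\Lambda$ of animated rings, the following are equivalent:
\begin{enumerate}
\item\label{m1} It is ind-smooth.
\item\label{m2} It is pointwise regular, and there is a multiplicative subset $S$ of $\Lambda$ such that $S^{-1}\Lambda$ and all $\Lambda/s$ with $s\in S$ are tame over $R$.
\item\label{m3} It is pointwise regular, and every point of $\Spec\Lambda$ lies in a tame slice of the form $\Lambda[1/s]/(f_1,\ldots,f_n)$.
\item\label{m4} It is pointwise regular, and there is a ring map $\Lambda_0\to\Lambda$, with $\Spec\Lambda_0$ a Noetherian space, such that every prime $\fp$ of $\Lambda_0$ contains elements $f_1,\ldots,f_n$ for which $\Lambda_\fp/(f_1,\ldots,f_n)$ is tame.
\end{enumerate}
If these hold, then every slice of $\Lambda$ is tame.
\end{theorem}

By the last sentence, the test can be run on any constructible stratification one likes. In (\ref{m4}), $\Lambda_0$ need not be an $R$-algebra.

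\begin{corollary}\label{cor}
An $R$-algebra $\Lambda$ is ind-smooth in each of the following cases:
\begin{enumerate}
\item\label{c1} Every point of $\Spec\Lambda$ lies in a slice $\Lambda[1/s]/(f_1,\ldots,f_n)$ that is ind-smooth over $R$.
\item\label{c2} There are a multiplicative subset $S$ of $\Lambda$ and an $R$-algebra map $\Lambda\to\Lambda'$ inducing isomorphisms $\Lambda/s\cong\Lambda'/s$ for all $s\in S$, such that $S^{-1}\Lambda$ and $\Lambda'$ are ind-smooth over $R$.
\item\label{c3} There is a Nisnevich cover $\Lambda\to\Lambda'$ with $\Lambda'$ ind-smooth over $R$.
\item\label{c4} $\Lambda$ is a valuation ring with a prime $\fp$ such that $\Lambda_\fp$ and $\Lambda/\fp$ are ind-smooth over $R$.
\end{enumerate}
\end{corollary}

Part (\ref{c4}) is a counterpart of the reduction of local uniformization to rank one \cite{novacoski-spivakovsky}. We do not prove that valuation rings of positive characteristic are ind-smooth.

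Following \cite[Definition 1.5]{tang}, a ring map is \emph{$d$-smooth} if it is compact and its cotangent complex has tor-amplitude in $[0,d]$; filtered colimits of such maps are \emph{ind-$d$-smooth}. Tang's main theorem \cite[Theorem 1.7]{tang} says that $\Lambda$ is ind-$d$-smooth over $R$ if, for some multiplicative subset $S$ of $R$, this holds after base change to $S^{-1}R$ and to every $R/r$ with $r\in S$. For $d\ge1$ we obtain a complete answer, a nonlinear form of Lazard's theorem in which no slicing is needed.

\begin{theorem}\label{thm-d}
Let $d\ge1$. A map $R\to\Lambda$ of animated rings is ind-$d$-smooth if and only if $\LL_{\Lambda/R}$ has tor-amplitude in $[0,d]$.
\end{theorem}

\begin{remark}
Theorems \ref{main} and \ref{thm-d} contain \cite[Theorem 1.7]{tang}; see the beginning of \S\ref{section-proofs}. Theorem \ref{thm-d} also shows that all perfect $\mathbb{F}_p$-algebras are ind-$1$-smooth over $\mathbb{F}_p$ and, by \cite[Theorem 6.5.8]{gabber-ramero}, that all extensions of valuation rings are ind-$1$-smooth. Under additional hypotheses, Popescu \cite{popescu-ci} writes extensions of valuation rings as filtered colimits of classical complete intersections. Our complete intersections may have higher homotopy, so we do not recover his conclusion.
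\end{remark}

One would like Theorem \ref{thm-d} to hold for $d=0$, at least for flat maps with ind-smooth fibers. This is false, and so are the other natural candidates.

\begin{theorem}\label{thm-examples}\leavevmode
\begin{enumerate}
\item\label{e1} There are a rank one valuation ring $\OO$, ind-smooth over $\RR$, and a flat classical $\OO$-algebra $\Lambda$ with the following properties. The module $\LL_{\Lambda/\OO}$ is flat, both fibers of $\OO\to\Lambda$ are smooth, and $\Lambda\otimes_\RR\CC$ is ind-smooth over $\CC$. However, $\Lambda$ is ind-smooth neither over $\OO$ nor over $\RR$.
\item\label{e2} Over every field $k$ there is an algebra that is not ind-smooth, although each of its local rings is $k$ or a local ring of the affine line.
\end{enumerate}
\end{theorem}

So ind-smoothness is not characterized by any condition that descends along finite \'etale base change, nor by any condition on local rings. Moreover, ``Nisnevich'' cannot be replaced by ``\'etale'' in Corollary \ref{cor}, and neither finiteness hypothesis can be dropped from Theorem \ref{thm-popescu}.

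\begin{remark}[Sources of the method]
The proof of Theorem \ref{main} enlarges the smooth locus of a model one slice at a time, by a lifting lemma followed by a desingularization lemma. This plan goes back to Popescu; see \cite[\texttt{07BW}]{stacks}. The use of animated rings, and of affine blowups for the lifting lemma, is Tang's. Our desingularization lemma is an animated form of Elkik's approximation theorem \cite{elkik} and follows her strategy; classical non-Noetherian versions are in \cite[\S5.4]{gabber-ramero} and \cite[\S2.2]{bouthier-cesnavicius}. With classical quotients, Elkik's theorem can fail for non-Noetherian rings \cite{nakazato}. What allows us to slice by $f_1,\ldots,f_n\in\Lambda$ is that we never ask for $R[t_1,\ldots,t_n]\to\Lambda$ to be regular. We measure smoothness over $R$ throughout, and let the lifts of the $f_i$ move.
\end{remark}

\subsection{Conventions}
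Rings are commutative, and animated unless called classical; see \cite[\S25]{sag} and \cite[\S2]{tang}. Modules are connective complexes. Spectra, ideals, kernels, multiplicative subsets and surjectivity refer to $\pi_0$. A complex has \emph{tor-amplitude $\le d$} if its tensor product with every discrete module is $d$-truncated; a module of tor-amplitude $\le0$ is \emph{flat}. We write $\Perf_{[0,d]}$ for the perfect modules of tor-amplitude $\le d$. For a ring map $A\to\Lambda$, an $A$-complex $M$ and $x\in\Spec\Lambda$, put $M(x)=M\otimes_Ak(x)$.

For a sequence $f=(f_1,\ldots,f_n)$ in $\Lambda$, we write $\Lambda/(f)$ for the animated quotient, $\ideal f$ for the ideal of $\pi_0\Lambda$ that it generates, and $f^m$ for $(f_1^m,\ldots,f_n^m)$. The vanishing locus of $f$ is $\V(f)$, with complement $\D(f)$.

The models of an $R$-algebra $\Lambda$ form a filtered category with colimit $\Lambda$. A model $B$ \emph{refines} $A$ if there is a map $A\to B$ of models. Thus $\Lambda$ is ind-$d$-smooth if and only if every model has a $d$-smooth refinement. For a model $A$, let $U(A)\subseteq\Spec\Lambda$ be the preimage of the smooth locus of $A$ over $R$.

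\section{Animated ring theory}

\subsection{Recollections}
A compact $R$-algebra $A$ has perfect cotangent complex, and $\pi_0A$ is finitely presented over $\pi_0R$. A perfect complex $M$ has tor-amplitude $\le d$ near a point $x$ if and only if $\pi_iM(x)=0$ for $i>d$, and these points form a quasi-compact open set. In particular $U(A)$ is the quasi-compact open set of points $x$ with $\pi_i\LL_{A/R}(x)=0$ for all $i\ge1$. We also use the following.

\begin{proposition}\label{recall}
Let $P\to\Lambda$ be a ring map with fiber $I$.
\begin{enumerate}
\item\label{hurewicz} \cite[Proposition 25.3.6.1]{sag} If $I$ is $c$-connective with $c\ge0$, then $\LL_{\Lambda/P}$ is $(c+1)$-connective, and the universal derivation $I[1]\to\LL_{\Lambda/P}$ induces an isomorphism $\pi_cI\otimes_{\pi_0P}\pi_0\Lambda\cong\pi_{c+1}\LL_{\Lambda/P}$. Hence if $\pi_0P=\pi_0\Lambda$ and $\LL_{\Lambda/P}$ is $(c+1)$-connective, then $I$ is $c$-connective.
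\item\label{quotient} \cite[Proposition 2.18, Corollary 2.19]{tang} For a $P$-module $M$ with a map to $I$, let $P\sslash M=P\otimes_{\LSym_PM}P$ be the universal $P$-algebra in which $M\to P$ is nullhomotopic. Its cotangent complex over $P$ is the base change of $M[1]$, and $\LL_{\Lambda/(P\sslash M)}$ is the cofiber of the map $M[1]\otimes_P\Lambda\to\LL_{\Lambda/P}$ given by the universal derivation.
\item\label{spread} \cite[Lemma 2.24, Corollary 2.27]{tang} Let $u\in P$, and let $C'$ be a model of the $P[1/u]$-algebra $\Lambda[1/u]$. Then the $P$-algebra $\Lambda$ has a model $C$ admitting a smooth map $C'\to C[1/u]$ of models of $\Lambda[1/u]$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{presentation}
Let $P\to C$ be a compact surjection such that $\LL_{C/P}[-1]$ is free. Then $C\cong P[1/u]/(G_1,\ldots,G_c)$ for some $u,G_1,\ldots,G_c\in P$.
\end{lemma}

\begin{proof}
Lift a basis to elements $G_i$ of $\fib(P\to C)$. They generate the finitely generated kernel modulo its square. By Nakayama's lemma they generate it after inverting some $u$ that maps to $1$. Then $P[1/u]/(G)\to C$ is bijective on $\pi_0$ and has trivial cotangent complex, so it is an isomorphism by Proposition \ref{recall}(\ref{hurewicz}).
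\end{proof}

\begin{lemma}\label{open-refine}
Let $A$ be a model of $\Lambda$.
\begin{enumerate}
\item\label{everywhere} If $U(A)=\Spec\Lambda$, then $A$ has a smooth refinement.
\item\label{coordinates} Suppose $U(A)=\D(f_1,\ldots,f_n)$, and let $R[t]=R[t_1,\ldots,t_n]$ map to $\Lambda$ by $t_i\mapsto f_i$. Then $A$ is refined by a compact $R[t]$-algebra $A_1\to\Lambda$ such that every $A_1[1/t_i]$ is smooth over $R[t]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\D(h_1,\ldots,h_l)$ be the smooth locus of $A$. In (\ref{everywhere}), the $h_j$ generate the unit ideal of $\Lambda$, and we take $A[y]/(1-\sum_jy_jh_j)$. In (\ref{coordinates}), some powers $f_i^e$ lie in the ideal of $\Lambda$ generated by the $h_j$, and we take $A_1=A[t,y]/(t_i^e-\sum_jy_{ij}h_j)_i$. Then $A_1[1/h_j]$ is a polynomial algebra over $A[1/h_j][t]$, and $\D(t_i)\subseteq\D(h_1,\ldots,h_l)$ in $\Spec A_1$.
\end{proof}

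A surjection $T\to\Lambda$ with kernel $\fk$ is \emph{henselian} if $(\pi_0T,\fk)$ is a henselian pair. Then $\fk$ lies in the Jacobson radical, and each $T/(g)\to\Lambda/(g)$ is henselian too. \'Etale algebras depend only on $\pi_0$, so we can henselize a polynomial presentation: every ring map $B\to\Lambda$ factors as an ind-smooth map $B\to T$ followed by a henselian surjection.

For a surjection $T\to\Lambda$ and a finite sequence $g$ in $T$, put
\[
T\{g\}=T/(g)\times_{\Lambda/(g)}\Lambda .
\]

\begin{lemma}\label{braces}
Let $T\to\Lambda$ be a surjection with kernel $\fk$ and fiber $\iota\colon K\to T$.
\begin{enumerate}
\item The map $T\to T\{g\}$ is surjective with kernel $\ideal g\fk$. If $g$ is a single element, its fiber is $g\iota\colon K\to T$.
\item If $\ideal g\subseteq\ideal{g'}$, there is a $T$-algebra map $T\{g\}\to T\{g'\}$ over $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
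The fiber of $T\to T\{g\}$ is $K\otimes_{\Z[t]}\fib(\Z[t]\to\Z)$, where $t\mapsto g$. This gives (1). For (2), choose a $T$-algebra map $T/(g)\to T/(g')$ and base change it to $\Lambda$.
\end{proof}

\subsection{Cotangent complexes}
The next lemma expresses a bound on tor-amplitude at finite level.

\begin{lemma}\label{lazard}
Let $(R_\alpha\to A_\alpha)$ be a filtered system of compact ring maps with colimit $R\to\Lambda$, and let $d\ge0$. Then $\LL_{\Lambda/R}$ has tor-amplitude $\le d$ if and only if, for every $\alpha$, there is a map $\alpha\to\beta$ such that
\[
\LL_{A_\alpha/R_\alpha}\otimes_{A_\alpha}A_\beta\to\LL_{A_\beta/R_\beta}
\]
factors through an object of $\Perf_{[0,d]}(A_\beta)$.
\end{lemma}

\begin{proof}
We have $\LL_{\Lambda/R}=\colim\LL_{A_\alpha/R_\alpha}$, which gives ``if''. For the converse, we claim that a map from a perfect complex to a module $M$ of tor-amplitude $\le d$ factors through $\Perf_{[0,d]}$. For $d=0$ this is Lazard's theorem \cite[Theorem 7.2.2.15]{ha}. For $d>0$, write $M$ as the cofiber of a map $M'\to F$ with $F$ free and $M'$ a module of tor-amplitude $\le d-1$. By induction $M'$ is a filtered colimit of objects of $\Perf_{[0,d-1]}$, and each of them maps to a finite free summand of $F$. The claim follows. Apply it to $\LL_{A_\alpha/R_\alpha}\otimes\Lambda\to\LL_{\Lambda/R}$, and descend the factorization to some $\beta$ by compactness.
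\end{proof}

\subsection{Tame algebras}
We collect the formal properties of Definition \ref{def-tame}.

\begin{lemma}\label{tight}
Let $C$ be a model of an $R$-algebra $E$, and let $x\in\Spec E$.
\begin{enumerate}
\item\label{t1} If $x\in U(C)$, then $C$ is tight at $x$. The converse holds if $E$ is pointwise regular.
\item\label{t2} If a map $C\to C'$ of models is smooth at the image of $x$, then $C$ is tight at $x$ if and only if $C'$ is.
\item\label{t3} If $f\in C$ vanishes at $x$, then $C$ is tight at $x$ if and only if the model $C/f$ of $E/f$ is.
\item\label{t4} Slices of a tame algebra are tame.
\item\label{t5} If $E$ is ind-smooth over a compact $R$-algebra $R'$, then $E$ is tame over $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (\ref{t1}) is clear. In (\ref{t2}), $\pi_i\LL_{C/R}(x)=\pi_i\LL_{C'/R}(x)$ for $i\ge1$. For (\ref{t3}), the cofiber of $\LL_{C/R}(x)\to\LL_{(C/f)/R}(x)$ is $k(x)[1]$, and likewise for $E$, compatibly. By the long exact sequences, for $i\ge1$ the two maps whose injectivity is in question have the same kernel.

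A tame algebra is the filtered colimit of its tight models. Its quotients and localizations are therefore filtered colimits of quotients and localizations of tight models, so (\ref{t4}) follows from (\ref{t2}) and (\ref{t3}). In (\ref{t5}), $R'$ is a tight model because $\LL_{E/R'}$ is flat. By (\ref{t2}), so is every smooth $R'$-algebra mapping to $E$.
\end{proof}

\begin{lemma}\label{flat-on-slice}
Let $\Lambda$ be pointwise regular over $R$, and let $E=S^{-1}\Lambda/(f_1,\ldots,f_n)$ be a tame slice. Then $\LL_{\Lambda/R}\otimes_\Lambda E$ is flat.
\end{lemma}

\begin{proof}
We have $\LL_{E/\Lambda}=E^{\oplus n}[1]$. For a tight model $C$ of $E$, let $M_C$ be the fiber of $\LL_{C/R}\otimes_CE\to\LL_{E/\Lambda}$; it is a perfect module. For $i\ge1$ and $x\in\Spec E$, the maps
\[
\pi_i\LL_{C/R}(x)\to\pi_i\LL_{E/R}(x)\to\pi_i\LL_{E/\Lambda}(x)
\]
are injective, by tightness and by pointwise regularity. As $\pi_{i+1}\LL_{E/\Lambda}(x)=0$, we get $\pi_iM_C(x)=0$. So $M_C$ is projective, and $\LL_{\Lambda/R}\otimes_\Lambda E=\colim_CM_C$ is flat.
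\end{proof}

The next notion lets us treat the conditions of Theorem \ref{main} together.

\begin{definition}\label{def-exhaust}
Let $\mathcal E$ be a set of slices of $\Lambda$, each remembered with its $S$ and $f$. Let $\mathcal Z$ be the smallest set of closed subsets of $\Spec\Lambda$ that contains $\emptyset$, and that contains $Z$ whenever there is a slice $S^{-1}\Lambda/(f)$ in $\mathcal E$ with
\[
Z\cap\Spec S^{-1}\Lambda\subseteq\V(f)\qquad\text{and}\qquad Z\cap\V(s)\in\mathcal Z\ \text{ for all }s\in S.
\]
We say that $\mathcal E$ \emph{exhausts} $\Lambda$ if $\Spec\Lambda\in\mathcal Z$.
\end{definition}

\begin{lemma}\label{exhaust}
Each of the following sets of slices exhausts $\Lambda$:
\begin{enumerate}
\item $S^{-1}\Lambda$ together with all $\Lambda/s$ for $s\in S$, where $S$ is a multiplicative subset;
\item one slice $\Lambda_\fp/(f)$ with $f_i\in\fp$ for each prime $\fp$ of $\Lambda_0$, where $\Lambda_0\to\Lambda$ is a ring map and $\Spec\Lambda_0$ is Noetherian.
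\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the slice $\Lambda/s$, with multiplicative subset $\{1\}$, gives $\V(s)\in\mathcal Z$. Then $S^{-1}\Lambda$ gives $\Spec\Lambda\in\mathcal Z$. In (2), the preimage of every closed $Y\subseteq\Spec\Lambda_0$ lies in $\mathcal Z$, by Noetherian induction. Indeed, if $\fp$ is a generic point of $Y$, then $Y\cap\Spec(\Lambda_0)_\fp=\{\fp\}$, and $Y\cap\V(s)\ne Y$ for $s\notin\fp$.
\end{proof}

\begin{lemma}\label{amplitude}
Suppose that $\mathcal E$ exhausts $\Lambda$, and let $M$ be a $\Lambda$-module. If $M\otimes_\Lambda E$ has tor-amplitude $\le d$ for all $E\in\mathcal E$, then so does $M$.
\end{lemma}

\begin{proof}
Call a discrete module $N$ good if $M\otimes_\Lambda N$ is $d$-truncated. Good modules are closed under filtered colimits, extensions, and kernels of surjections. We show by induction on $Z\in\mathcal Z$ that every $N$ supported in $Z$ is good. Let $E=S^{-1}\Lambda/(f)$ be as in Definition \ref{def-exhaust}. The kernel and cokernel of $N\to S^{-1}N$ are filtered unions of modules supported in sets $Z\cap\V(s)$, so they are good. Each $f_i$ acts locally nilpotently on $S^{-1}N$, so $S^{-1}N$ is a filtered union of iterated extensions of $\pi_0E$-modules and is good. Hence $N$ is good.
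\end{proof}

\section{Proofs of the main results}\label{section-proofs}

We first derive the consequences of Theorems \ref{main} and \ref{thm-d} that need no further work.

In the situation of \cite[Theorem 1.7]{tang}, $\LL_{\Lambda/R}$ has tor-amplitude $\le d$ by Lemmas \ref{exhaust} and \ref{amplitude}. For $d\ge1$, Theorem \ref{thm-d} then applies. For $d=0$, the algebras $S^{-1}\Lambda$ and $\Lambda/r$ are ind-smooth over $R$ and $R/r$ respectively. They are thus tame by Lemma \ref{tight}(\ref{t5}), and Theorem \ref{main}(\ref{m2}) applies.

\begin{proof}[Proof of Corollary \ref{cor} and Theorem \ref{thm-divisor}]
(\ref{c1}) For a slice $E$ and $x\in\Spec E$, the map $\pi_i\LL_{\Lambda/R}(x)\to\pi_i\LL_{E/R}(x)$ is injective for $i\ge1$. So $\Lambda$ is pointwise regular, and Theorem \ref{main}(\ref{m3}) applies. Theorem \ref{thm-divisor} is a special case.

(\ref{c2}) Each $\Lambda/s$ is a slice of $\Lambda'$, hence tame. Since $\LL_{\Lambda'/\Lambda}$ vanishes modulo $s$, we have $\LL_{\Lambda/R}(x)=\LL_{\Lambda'/R}(x)$ for $x\in\V(s)$. All remaining points lie in $\Spec S^{-1}\Lambda$. So Theorem \ref{main}(\ref{m2}) applies.

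(\ref{c3}) Pointwise regularity is clear. The \'etale cover has a section over each residue field, hence over some slice $E=\Lambda[1/s]/(f)$ through each point. Then $E$ is a localization of the slice $E\otimes_\Lambda\Lambda'$ of $\Lambda'$, so it is tame. Apply Theorem \ref{main}(\ref{m3}).

(\ref{c4}) Apply (\ref{c2}) with $S=\Lambda\setminus\fp$ and $\Lambda'=\Lambda/\fp$, noting that $\fp\subseteq s\Lambda$ for $s\in S$.
\end{proof}

\subsection{The case $d\ge1$}
This subsection proves Theorem \ref{thm-d} and is independent of the later ones. The ``only if'' part is clear, so suppose that $\LL_{\Lambda/R}$ has tor-amplitude $\le d$.

We first reduce to the case where $R$ and $\Lambda$ have countable homotopy groups. Write $R\to\Lambda$ as a filtered colimit of maps $R_\alpha\to A_\alpha$ between compact $\Z$-algebras. These have countable homotopy groups. A given model of $\Lambda$ maps to some $A_{\alpha_0}\otimes_{R_{\alpha_0}}R$. Choose $\alpha_0\to\alpha_1\to\cdots$ so that each step has the factorization property of Lemma \ref{lazard}, and let $R_\infty\to A_\infty$ be the colimit along this sequence. By the same lemma, $\LL_{A_\infty/R_\infty}$ has tor-amplitude $\le d$. If $R_\infty\to A_\infty$ is ind-$d$-smooth, then so is its base change to $R$, and the given model has a $d$-smooth refinement. This completes the reduction.

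Choose a surjection $P_0\to\Lambda$ from a polynomial $R$-algebra in countably many variables. Given $P_c\to\Lambda$ with $c$-connective fiber, choose a countably generated free module $H$ and a map from $H[c]$ to the fiber that is surjective on $\pi_c$, and put $P_{c+1}=P_c\sslash H[c]$. By Proposition \ref{recall}, $P_{c+1}\to\Lambda$ has $(c+1)$-connective fiber. Let $P=P_{d-1}$. It is ind-$(d-1)$-smooth over $R$ and has countable homotopy groups. Write the fiber of $P\to\Lambda$ as $I[d-1]$, with $I$ connective, and let $\fk$ be the kernel. The complex $\LL_{\Lambda/P}$ is $d$-connective and has tor-amplitude $\le d$. So $\LL_{\Lambda/P}=M[d]$ for a flat $\Lambda$-module $M$, and $\pi_0M=\pi_0I/\fk\pi_0I$.

Let $F\to I$ be a map from a finite free $P$-module, and let $\xi$ be in the kernel of $\pi_0F/\fk\pi_0F\to\pi_0M$. We claim that there is a factorization $F\to F'\to I$, with $F'$ finite free, such that $\xi$ dies in $\pi_0F'/\fk\pi_0F'$. By flatness of $\pi_0M$, such a factorization exists modulo $\fk$. Lift it to maps $F\to G\to I$ with $G$ finite free. Their composite differs from the given map by a map with image in $\fk\pi_0I$. This difference therefore factors as $F\to G'\to I$, where $G'$ is finite free and the matrix of $F\to G'$ has entries in $\fk$. Then $F'=G\oplus G'$ proves the claim.

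Only countably many elements have to be hit or killed. So we can build a sequence $F_1\to F_2\to\cdots$ of finite free $P$-modules over $I$ whose colimit $F_\infty$ has two properties: $\pi_0F_\infty\to\pi_0I$ is surjective, and $\pi_0F_\infty/\fk\pi_0F_\infty\to\pi_0M$ is bijective. Put
\[
\Lambda'=P\sslash F_\infty[d-1]=\colim_jP\sslash F_j[d-1].
\]
This is ind-$d$-smooth over $P$, hence over $R$. The map $\Lambda'\to\Lambda$ is bijective on $\pi_0$: this is automatic for $d\ge2$, and follows from the first property for $d=1$. By the second property, the map $F_\infty\otimes_P\Lambda\to M$ of flat modules is an isomorphism, so $\LL_{\Lambda/\Lambda'}=0$. Hence $\Lambda'=\Lambda$ by Proposition \ref{recall}(\ref{hurewicz}). \qed

\subsection{The lifting problem}
An algebra with flat cotangent complex need not lift along nilpotent thickenings, but its models do, in the following sense.

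\begin{proposition}\label{thickening}
Suppose that $\LL_{\Lambda/R}$ is flat. Let $A$ be a model of $\Lambda$ and $m\ge1$. Then $A$ has a refinement $A'$ with the following property. For every surjection $T\to T'$ of $R$-algebras whose kernel $\fn$ satisfies $\fn^m=0$, and every map $A'\to T'$, the composite $A\to T'$ lifts to $T$.
\end{proposition}

\begin{proof}
Choose $e$ with $\LL_{A/R}\in\Perf_{[0,e]}(A)$. By Lemma \ref{lazard}, there are models $A=A_0\to A_1\to\cdots\to A_{m+e}=A'$ such that each $\LL_{A_{j-1}/R}\otimes A_j\to\LL_{A_j/R}$ factors through a finite projective module. Suppose that $A_j$ maps to a ring of which we are given a square-zero extension by a module $M$. The obstruction to lifting $A_{j-1}$ is a composite $\LL_{A_{j-1}/R}\to\LL_{A_j/R}\to M[1]$, so it vanishes.

We now write $T$ as the limit of a tower of square-zero extensions $\cdots\to T_1\to T_0=T'$. Put $c_j=\max\{0,j-m+1\}$. Suppose that $T\to T_j$ has been constructed, with $c_j$-connective fiber $K_j$ and kernel $\fn_j\subseteq\fn$. By Proposition \ref{recall}(\ref{hurewicz}), truncation gives a map
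\[
\LL_{T_j/T}\to M_j[1],\qquad M_j=(\pi_{c_j}K_j/\fn_j\pi_{c_j}K_j)[c_j].
\]
Let $T_{j+1}$ be the corresponding square-zero extension. It is a $T$-algebra, and $K_{j+1}$ is the fiber of the projection $K_j\to M_j$. For $j<m$ we get $\pi_0K_{j+1}=\fn_j\pi_0K_j$, so $\pi_0K_m\subseteq\fn^m\pi_0K_0=0$. For $j\ge m$ we have $\fn_j=0$, so $K_{j+1}$ is $(c_j+1)$-connective. Thus the construction continues, and $T=\lim T_j$.

By the first paragraph, $A\to T_0$ lifts to $T_{m+e}$. For $j\ge m+e$ the module $M_j$ is $e$-connective, so every map $\LL_{A/R}\to M_j[1]$ is null. Hence the lift extends up the whole tower.
\end{proof}

\subsection{The lifting lemma}
The first lemma is a local form of \cite[Lemma 3.3]{tang}. The algebra in its proof is the affine blowup algebra of \cite[Proposition 2.32]{tang}.

\begin{lemma}\label{lifting-one}
Let $P\to\Lambda$ be a ring map, $r\in P$, and $C$ be a model of the $P/r$-algebra $\Lambda/r$. Then the $P$-algebra $\Lambda$ has a model $B$, with a map $C\to B/r$ of models, such that:
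\begin{enumerate}
\item $B[1/r]$ is smooth over $P$;
\item $C\to B/r$ is smooth over each $y\in\Spec C$ with $\pi_i\LL_{C/(P/r)}(y)=0$ for all $i\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Adjoin finitely many variables to $P$, lifting their images to $\Lambda$, so that $P/r\to C$ is surjective. This does not affect the condition on $y$. Consider the functor $T\mapsto\Hom_{P/r}(C,T/r)$ on $P$-algebras. If $C=(P/r)/(G_1,\ldots,G_c)$, it is corepresented by
\[
P[w_1,\ldots,w_c]/(G_1-rw_1,\ldots,G_c-rw_c),
\]
whose reduction modulo $r$ is $C[w_1,\ldots,w_c]$. Every surjective $P/r$-algebra is built from these by iterated colimits, so the functor is always corepresented by some $B$. The given map $C\to\Lambda/r$ yields $B\to\Lambda$.

The functor commutes with filtered colimits, so $B$ is compact. It is trivial on $P[1/r]$-algebras, so $B[1/r]=P[1/r]$. Finally, the formation of $B$ commutes with localization of $P$. Near a point $y$ as in (2), $\LL_{C/(P/r)}[-1]$ is free, so Lemma \ref{presentation} puts us in the explicit case above.
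\end{proof}

\begin{lemma}\label{lifting}
Let $\Lambda$ be pointwise regular over $R$, and let $R[t]=R[t_1,\ldots,t_n]$ map to $\Lambda$ by $t_i\mapsto f_i$. Let $C$ be a model of the $R$-algebra $\Lambda/(f)$. Then there are a compact $R[t]$-algebra $B\to\Lambda$ and a map $C\to B/(t)$ of models, such that $U(B)$ contains $\D(f)$ and all points at which $C$ is tight.
\end{lemma}

Here $U(B)$ and tightness refer to the base $R$, not $R[t]$.

\begin{proof}
Put $P_i=R[t]/(t_1,\ldots,t_i)$, a polynomial $R$-algebra, and $\Lambda_i=\Lambda/(f_1,\ldots,f_i)$. Let $C_n=C$. Given a model $C_i$ of the $P_i$-algebra $\Lambda_i$, apply Lemma \ref{lifting-one} to $t_i\in P_{i-1}$. This gives a model $C_{i-1}$ of $\Lambda_{i-1}$ and a map $C_i\to C_{i-1}/t_i$.

Where $f_i$ is invertible, $C_{i-1}$ is smooth over $R$, hence tight. Suppose next that $C_i$ is tight at $x\in\Spec\Lambda_i$. By pointwise regularity, $\LL_{\Lambda_i/R}(x)$ is $1$-truncated. Hence so is $\LL_{C_i/R}(x)$, and therefore so is $\LL_{C_i/P_i}(x)$. Thus $C_i\to C_{i-1}/t_i$ is smooth at $x$, and $C_{i-1}$ is tight at $x$ by Lemma \ref{tight}(\ref{t2}),(\ref{t3}).

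So $B=C_0$ is tight at all the required points, and these lie in $U(B)$ by Lemma \ref{tight}(\ref{t1}).
\end{proof}

\subsection{The desingularization lemma}
The following form of Elkik's theorem needs no hypothesis on torsion. It is essential that $N$ does not depend on $T\to\Lambda$.

\begin{proposition}[cf.\ \cite{elkik}]\label{elkik}
Let $A$ be a compact $R$-algebra, and let $t_1,\ldots,t_n\in R$ be such that each $A[1/t_i]$ is smooth over $R$. Then there is an $N\ge1$ with the following property. For every henselian surjection $T\to\Lambda$ of $R$-algebras, every map $A\to\Lambda$ that lifts to $T\{t^N\}$ lifts to $T$.
\end{proposition}

\begin{proof}
The hypothesis says that $A\to\Lambda/(t^N)$ lifts to $T/(t^N)$. Suppose that the case $n=1$ is known, and let $N$ work for each $t_i$. Applying that case to the henselian surjections
\[
T/(t_1^N,\ldots,t_{i-1}^N)\to\Lambda/(t_1^N,\ldots,t_{i-1}^N)
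\]
and the elements $t_i$, for $i=n,\ldots,1$, gives the result. So assume $n=1$ and write $t=t_1$.

\emph{Step 1: choice of $N$.} We may replace $A$ by any algebra that satisfies the same hypotheses and has $A$ as a retract. Choose a surjection $P\to A$ from a finitely generated polynomial $R$-algebra, and replace $A$ by $\LSym_A(\LL_{A/P}[-1])$. After inverting $t$, the module $\LL_{A/P}[-1]$ is a projective complement of $\LL_{A/R}$ in a free module. So the new $A[1/t]$ is smooth with free cotangent complex.

Now take a surjection onto $A[1/t]$ from a finitely generated polynomial $R[1/t]$-algebra. Its shifted cotangent complex is stably free, and becomes free after we add variables mapping to $0$. By Lemma \ref{presentation}, $A[1/t]$ is thus an animated quotient of a polynomial $R[1/t]$-algebra by finitely many equations. Multiplying the variables, and then the equations, by powers of $t$, we obtain a map
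\[
A_0=R[x_1,\ldots,x_p]/(F_1,\ldots,F_c)\to A
\]
that becomes an isomorphism after inverting $t$. Choose $e\ge1$ such that:
\begin{itemize}
\item multiplication by $t^e$ is nullhomotopic on the perfect complex $\LL_{A/A_0}$;
\item there is a $p\times c$ matrix $\Sigma$ over $\pi_0R[x]$ with $(\partial F/\partial x)\Sigma=t^e$ in $\pi_0A_0$.
\end{itemize}
This is possible because $\LL_{A/A_0}[1/t]=0$ and $A_0[1/t]$ is smooth. We take $N=3e+1$.

Let $\iota\colon K\to T$ be the fiber of $T\to\Lambda$, let $\fk$ be the kernel, and write $T_m=T\{t^m\}$. The fiber of $T\to T_m$ is $t^m\iota\colon K\to T$, and for $m'\le m$ the map $T_m\to T_{m'}$ induces $t^{m-m'}$ on these fibers. Fix a map $A\to T_N$, and put $m=N-e=2e+1$.

\emph{Step 2: the composite $A_0\to T_m$ lifts to $T$.} The map $A_0\to T_N$ is described by a point $a\in T^p$ and a lift $w\in K^c$ of $F(a)$ along $t^N\iota$. The composite to $T_m$ is then described by $(a,t^ew)$. Write $F(a+x)=F(a)+G(x)x$, where $G$ is a $c\times p$ matrix over $\pi_0T[x]$ and $G(0)=J$ is the Jacobian matrix at $a$. For $v\in K^p$, the same map $A_0\to T_m$ is also described by $a'=a+t^m\iota(v)$ and a lift of $F(a')$ whose class in $\pi_0K^c$ is
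\[
w'=t^ew+G(t^m\iota v)\,v .
\]
Indeed, $v$ defines a map from the surjection $T[x]\to T$, $x\mapsto0$, to the surjection $T\to T_m$. The induced map on fibers is $T[x]$-linear and sends $x$ to $v$, hence sends $G(x)x$ to $G(t^m\iota v)v$. If $w'=0$, then $a'$ and a nullhomotopy of $w'$ give the desired lift. So we must solve $w'=0$ in $\pi_0K^c$.

The entries of $F(a)$ lie in $t^N\fk$. Thus $J\Sigma(a)=t^e(1+\Theta)$ for a matrix $\Theta$ with entries in $\fk$. Put $\Sigma'=\Sigma(a)(1+\Theta)^{-1}$, so that $J\Sigma'=t^e$. Substitute $v=\Sigma'y$ with $y\in\pi_0K^c$. Since $m\ge e$, we get
\[
w'=t^e\bigl(w+y+Q(\iota y)\,y\bigr),
\]
where $Q$ is a $c\times c$ matrix of polynomials over $\pi_0T$ without constant term. Modulo $\fk$, the system $\iota w+\eta+Q(\eta)\eta=0$ has the solution $\eta=0$, with Jacobian matrix the identity. As $T\to\Lambda$ is henselian, it has a solution $\eta\in\fk^c$. Put $y=-(1+Q(\eta))^{-1}w$. Then $\iota y=\eta$, and so $w'=0$.

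Now $T$ is an $A_0$-algebra and $A\to T_m$ is a map of $A_0$-algebras. All maps below are $A_0$-algebra maps.

\emph{Step 3: for $l>e$ and any map $A\to T_l$, the composite $A\to T_{l-e}$ lifts to $T_{2l-2e}$.} For a $\Z[t]$-algebra $Z$, put
\[
\Phi(Z)=(T\otimes_{\Z[t]}Z)\times_{\Lambda\otimes_{\Z[t]}Z}\Lambda .
\]
There is a natural fiber sequence $K\otimes_{\Z[t]}Z\to\Phi(Z)\to\Lambda$. So $\Phi$ preserves pullbacks along surjections, and takes a trivial square-zero extension $Z\oplus M$ to $\Phi(Z)\oplus(K\otimes_{\Z[t]}M)$. Therefore it takes the square-zero extension classified by a $\Z[t]$-linear derivation $\delta$ to the one classified by a $T$-linear derivation $\Phi(\delta)$, and $\Phi(t^e\delta)=t^e\Phi(\delta)$.

Write $Z_i=\Z[t]/t^i$, so that $\Phi(Z_i)=T_i$, and put $j=l-e$. The square-zero extension $Z_{2j}\times_{Z_j}Z_l\to Z_l$ has ideal $(t^j)/(t^{2j})$. It is classified by the natural map $(t^l)/(t^{2l})\to(t^j)/(t^{2j})$ of cyclic modules, which is divisible by $t^e$. Hence the obstruction to lifting $A\to T_l$ to $T_{2j}\times_{T_j}T_l$ is $t^e$ times a map out of $\LL_{A/A_0}$, and it vanishes.

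\emph{Step 4: conclusion.} Put $l_0=m>2e$ and $l_{i+1}=2l_i-2e$; this sequence is strictly increasing. Step 3 gives maps $A\to T_{l_i}$ whose composites to $T_{l_i-e}$ are successive lifts of one another. They assemble to a map $A\to\widehat T=\lim_lT_l$ lifting $A\to\Lambda$. The fiber of $T\to\widehat T$ is the limit of the tower $\cdots\xrightarrow{t}K\xrightarrow{t}K$, on which $t$ is invertible. So
\[
T=\widehat T\times_{\widehat T[1/t]}T[1/t].
\]
Since $A_0[1/t]=A[1/t]$, the anima of $A_0$-algebra maps from $A$ to any $A_0[1/t]$-algebra is contractible. Hence $A\to\widehat T$ lifts to $T$.
\end{proof}

\subsection{Proof of the main theorem}
The three preceding subsections combine to enlarge the smooth locus of a model across a tame slice.

\begin{proposition}\label{key}
Suppose that $\LL_{\Lambda/R}$ is flat. Let $S^{-1}\Lambda/(f)$ be a tame slice, and let $A$ be a model of $\Lambda$ with $\D(f)\cap\Spec S^{-1}\Lambda\subseteq U(A)$. Then $A$ has a refinement $B'$ with $U(B')\supseteq U(A)\cup\D(s)$ for some $s\in S$.
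\end{proposition}

\begin{proof}
An open set containing $\Spec S^{-1}\Lambda[1/f_i]$ contains $\D(sf_i)$ for some $s\in S$. So after multiplying the $f_i$ by elements of $S$, which does not change the slice, we have $\D(f)\subseteq U(A)$. By Lemma \ref{tight}(\ref{t4}) we may lengthen the sequence $f$. We can therefore assume that $U(A)=\D(f_1,\ldots,f_n)$ with $n\ge1$. It now suffices to find a refinement $B'$ such that $U(B')$ contains $\D(f)$ and $\Spec S^{-1}\Lambda$.

By Lemma \ref{open-refine}(\ref{coordinates}), we may replace $A$ by a compact $R[t]$-algebra, with $t_i\mapsto f_i$, such that each $A[1/t_i]$ is smooth over $R[t]$. Let $N$ be given by Proposition \ref{elkik} for $A$ over $R[t]$. Let $A'$ be given by Proposition \ref{thickening} for $A$ over $R$, with $m=n^2N$.

Put $\bar A=A'/(t)$ and $\bar\Lambda=\Lambda/(f)$. By tameness, $\bar A$ maps to a tight model $C'$ of $S^{-1}\bar\Lambda$. The $\bar A$-algebra map $C'\to S^{-1}\bar\Lambda$ factors through $\bar\Lambda[1/s_0]$ for some $s_0\in S$. Apply Proposition \ref{recall}(\ref{spread}) to the map $\bar A[u]\to\bar\Lambda$, $u\mapsto s_0$, and the model $C'[u^{\pm1}]$. This gives a model $C$ of $\bar\Lambda$ refining $\bar A$, which by Lemma \ref{tight}(\ref{t2}) is tight at all points of $\Spec S^{-1}\bar\Lambda$. Lemma \ref{lifting} then gives a compact $R[t]$-algebra $B\to\Lambda$ with
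\[
U(B)\supseteq\D(f)\cup\Spec S^{-1}\Lambda ,
\]
and an $R[t]$-algebra map $A'\to B/(t)$ over $\bar\Lambda$.

Factor $B\to\Lambda$ as an ind-smooth map $B\to T$ followed by a henselian surjection with kernel $\fk$. We obtain an $R[t]$-algebra map $A'\to T\{t\}$ over $\Lambda$. The surjection $T\{t^{nN}\}\to T\{t\}$ has kernel $\ideal t\fk/\ideal{t^{nN}}\fk$, whose $n^2N$-th power is zero. By the choice of $A'$, the map $A\to T\{t\}$ lifts to an $R$-algebra map
\[
\phi\colon A\to T\{t^{nN}\}.
\]

The map $\phi$ need not be $R[t]$-linear, so we change the $R[t]$-algebra structure of $T$. Choose lifts $g_i\in T$ of the elements $\phi(t_i)$. For the structure given by $t_i\mapsto g_i$, both $\phi$ and $T\to\Lambda$ are $R[t]$-linear. Each $g_i$ is congruent to the old image of $t_i$ modulo $\ideal t\fk$. By Nakayama's lemma $\ideal g=\ideal t$, and hence $\ideal{t^{nN}}\subseteq\ideal{g^N}$. By Lemma \ref{braces}, $\phi$ induces a lift $A\to T\{g^N\}$ of $A\to\Lambda$, which is $R[t]$-linear for the new structure. Proposition \ref{elkik} now lifts $A\to\Lambda$ to $T$.

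As $A$ is compact over $R$, this lift factors through a smooth $B$-algebra $B'\to T$. Then $B'$ refines $A$, and $U(B')\supseteq U(B)$.
\end{proof}

\begin{theorem}\label{general}
If $R\to\Lambda$ is pointwise regular and $\Lambda$ is exhausted by tame slices, then $R\to\Lambda$ is ind-smooth.
\end{theorem}

\begin{proof}
By Lemmas \ref{flat-on-slice} and \ref{amplitude}, $\LL_{\Lambda/R}$ is flat. We show by induction on $Z\in\mathcal Z$ that every model $A$ with $U(A)\cup Z=\Spec\Lambda$ has a smooth refinement. For $Z=\emptyset$ this is Lemma \ref{open-refine}(\ref{everywhere}). Otherwise let $S^{-1}\Lambda/(f)$ be as in Definition \ref{def-exhaust}. The set $\D(f)\cap\Spec S^{-1}\Lambda$ is disjoint from $Z$, so it lies in $U(A)$. Proposition \ref{key} gives a refinement $B'$ with $U(B')\cup(Z\cap\V(s))=\Spec\Lambda$ for some $s\in S$, and the induction hypothesis applies to $B'$. The case $Z=\Spec\Lambda$ is the theorem.
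\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If (\ref{m1}) holds, then $\Lambda$ is pointwise regular, and all its slices are tame by Lemma \ref{tight}(\ref{t4}),(\ref{t5}). This gives (\ref{m2}), (\ref{m3}), (\ref{m4}) and the last assertion. Each of (\ref{m2}) and (\ref{m4}) implies (\ref{m1}), by Lemma \ref{exhaust} and Theorem \ref{general}.

It remains to deduce (\ref{m4}) from (\ref{m3}). The constructible topology is compact, so finitely many tame slices $\Lambda[1/s_j]/(f^{(j)})$ cover $\Spec\Lambda$. Let $\Lambda_0$ be the polynomial ring over $\Z$ with one variable for each of the elements $s_j$ and $f^{(j)}_i$. For a prime $\fp$ of $\Lambda_0$, choose generators $f$ of $\fp$ that include all the variables lying in $\fp$. If $\Lambda_\fp/(f)$ is zero, it is tame. Otherwise it has a point, which lies in the $j$-th slice for some $j$. Then $\fp$ contains the variables for $f^{(j)}$ but not the one for $s_j$. So $\Lambda_\fp/(f)$ is a slice of $\Lambda[1/s_j]/(f^{(j)})$, and it is tame.
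\end{proof}

\subsection{Popescu's theorem}
To prove Theorem \ref{thm-popescu} we need tame slices at single points. The following lemma plays the role of the analysis of residue fields in \cite[\texttt{07BW}]{stacks}, and treats separable and inseparable ones together.

\begin{lemma}\label{point}
Let $R\to\Lambda$ be a map of classical rings with $\LL_{\Lambda/R}$ flat. Suppose that $\Lambda$ is local, and that its maximal ideal $\fm$ is minimally generated by $f_1,\ldots,f_n$. Let $\fp\subseteq R$ be the preimage of $\fm$, and suppose that $\fp R_\fp$ is finitely generated. Then the animated quotient $\Lambda/(f)$ is tame over $R$.
\end{lemma}

\begin{proof}
Let $k=\Lambda/\fm$, and let $R[t]$ map to $\Lambda$ by $t_i\mapsto f_i$. Every model of $\Lambda/(f)$ maps to $A/(t)$ for some compact $R[t]$-algebra $A\to\Lambda$, so it suffices to refine $A/(t)$ by a tight model. Let $A'$ be given by Proposition \ref{thickening} for $A$ over $R$, with $m=2$.

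Choose a map $R[t,y]\to\Lambda$ extending the above, with finitely many variables $y$, whose image in $k$ contains that of $\pi_0A'$. Let $P$ be the localization of $R[t,y]$ at the preimage of $\fm$, with maximal ideal $\fc$ and residue field $F\subseteq k$. Then $\pi_0A'\to k$ factors through $F$. The ideal $\fc$ is finitely generated, because $\fp R_\fp$ is and $P/\fp P$ is Noetherian. The $t_i$ are linearly independent in $\fc/\fc^2$, since the $f_i$ are so in $\fm/\fm^2$. Complete them to a minimal system of generators of $\fc$ by elements $c_1,\ldots,c_q\in R[t,y]$. Write the image of $c_j$ in $\Lambda$ as $\sum_i\lambda_{ji}f_i$, and put
\[
C=R[t,y,z]\big/\bigl(c_j-\textstyle\sum_iz_{ji}t_i\bigr)_j\to\Lambda,\qquad z_{ji}\mapsto\lambda_{ji}.
\]

We claim that $C$ is smooth over $R$ at the preimage of $\fm$. The elements $\xi_j=c_j-\sum_i\lambda_{ji}t_i$ of $\fc/\fc^2\otimes_Fk$ are linearly independent and map to zero in $\fm/\fm^2$. The kernel of $\dd\colon\fc/\fc^2\otimes_Fk\to\Omega_{P/R}\otimes_Pk$ is $\pi_1\LL_{F/R}\otimes_Fk$, and it maps to $\fm/\fm^2$ by the composite
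\[
\pi_1\LL_{F/R}\otimes_Fk\to\pi_1\LL_{k/R}\to\pi_1\LL_{k/\Lambda}=\fm/\fm^2 .
\]
The first arrow is injective because $\pi_2\LL_{k/F}=0$ for every field extension. The second is injective because $\LL_{\Lambda/R}$ is flat. So the $\dd\xi_j$ are linearly independent. They are the differentials of the equations of $C$ at our point, which proves the claim.

Choose a surjection onto $\Lambda$ from a polynomial $C$-algebra, and let $T$ be its localization at the preimage of $\fm$. Then $T$ is a classical local ring, ind-smooth over $R$. Let $\fk$ be the kernel of $T\to\Lambda$. We have a map $P\to T$ with $\fc T=\ideal t$, hence a map $F\to T/\ideal t$. This gives a map
\[
A'\to T/\ideal t\times_k\Lambda=T/(\ideal t\cap\fk).
\]
The surjection from $T\{t\}$ onto this ring has kernel $(\ideal t\cap\fk)/\ideal t\fk$, whose square is zero. So we obtain a lift $\phi\colon A\to T\{t\}$.

Choose lifts $g_i\in T$ of $\phi(t_i)$. Since $t_i\in A$ maps to zero in $F$, we have $g=Ht$ for a matrix $H$ over $T$. As $g_i\mapsto f_i$ and the $f_i$ are minimal generators, $H$ becomes the identity over $k$. So $H$ is invertible and $\ideal g=\ideal t$. By Lemma \ref{braces}, $\phi$ induces a map $A\to T\{g\}$ over $\Lambda$, which is $R[t]$-linear for $t_i\mapsto g_i$. We thus get a factorization $A/(t)\to T/(g)\to\Lambda/(f)$. By compactness, $A/(t)$ maps to $B/(g)$ for a smooth $R$-algebra $B\to T$ to which $g$ lifts. This is a tight model of $\Lambda/(f)$, by Lemma \ref{tight}(\ref{t1}),(\ref{t3}).
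\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-popescu}]
Ind-smooth maps are pointwise regular. Conversely, for each prime $\fq$ of $\Lambda$ choose $f_1,\ldots,f_n\in\fq$ minimally generating $\fq\Lambda_\fq$. The slices $\Lambda_\fq/(f)$ exhaust $\Lambda$ by Lemma \ref{exhaust}. Each has a field as its $\pi_0$, so pointwise regularity says that $\LL_{\Lambda/R}$ is flat on each of them. By Lemma \ref{amplitude}, $\LL_{\Lambda/R}$ is flat.

Let $\fp\subseteq R$ be the preimage of $\fq$, and choose a prime $\fq'\subseteq\fq$ minimal over $\fp\Lambda$. The ideal $\fp\Lambda_{\fq'}$ contains a power of the finitely generated maximal ideal of $\Lambda_{\fq'}$, and the quotient by that power has finite length. So $\fp\Lambda_{\fq'}$ is finitely generated. As $R_\fp\to\Lambda_{\fq'}$ is faithfully flat, $\fp R_\fp$ is finitely generated too. By Lemma \ref{point} the slices $\Lambda_\fq/(f)$ are tame, and Theorem \ref{general} applies.
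\end{proof}

\subsection{Counterexamples}
All rings in this subsection are classical. We use the theorem of Grillet \cite{grillet} and Effros--Handelman--Shen \cite{ehs}, which concerns a directed partially ordered abelian group $G$. Assume that $ng\ge0$ with $n\ge1$ implies $g\ge0$, and that whenever $a_1,a_2\le b_1,b_2$, there is a $c$ with $a_1,a_2\le c\le b_1,b_2$. Then the monoid $G_{\ge0}$ is a filtered colimit of monoids $\N^r$.

\begin{proof}[Proof of Theorem \ref{thm-examples}(\ref{e1})]
Let $C=\RR[x,y]/(x^2+y^2+1)$, and consider the $\Q_{\ge0}$-graded domains
\[
W=\bigoplus_{q\ge0}\RR\,t^q\ \subseteq\ \Lambda'=\RR\oplus\bigoplus_{q>0}C\,t^q .
\]
Let $\OO$ be the localization of $W$ at the ideal $\fm$ of elements without constant term, and put $\Lambda=\Lambda'\otimes_W\OO$. Then $\OO$ is a rank one valuation ring, and it is ind-smooth over $\RR$ as the union of the rings $\RR[t^{1/n}]_{(t^{1/n})}$. The algebra $\Lambda$ is torsion-free, hence flat over $\OO$. Its closed fiber is $\RR$, since $Ct^q=t^{q/2}\cdot Ct^{q/2}$. Its generic fiber is a base change of $C$. So both fibers are smooth.

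With $z=x+iy$ we have $C\otimes_\RR\CC=\CC[z^{\pm1}]$. Thus $\Lambda'\otimes_\RR\CC$ is the monoid algebra $\CC[M]$, where
\[
M=\{(0,0)\}\cup(\Q_{>0}\times\Z)\subseteq\Q\times\Z .
\]
The order on $\Q\times\Z$ with positive cone $M$ satisfies the hypotheses recalled above. Only the last needs comment: if some $a_i$ equals some $b_j$, take this element as $c$, and otherwise choose the first coordinate of $c$ strictly between those of the $a_i$ and those of the $b_j$. So $\CC[M]$ is a filtered colimit of polynomial rings, and its localization $\Lambda\otimes_\RR\CC$ is ind-smooth over $\CC$.

Flatness of $\LL_{\Lambda/\OO}$ can be checked for the map $\CC[\Q_{\ge0}]\to\CC[M]$. Both rings are ind-smooth over $\CC$, so their cotangent complexes are flat modules of differentials. After base change to $\CC[M]$ these are torsion-free, and we may compute inside the differentials of the fraction field. Let $\fn\subseteq\CC[M]$ be spanned by the $t^qz^a$ with $q>0$. Multiplying $\dd(t^{q/2})$ and $\dd(t^{q/2}z)$ by monomials of degree $q/2$ in $t$, we find
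\[
\Omega_{\CC[M]/\CC}=\fn\,\dlog t\oplus\fn\,\dlog z,\qquad \Omega_{\CC[\Q_{\ge0}]/\CC}\otimes\CC[M]=\fn\,\dlog t .
\]
So the relative cotangent complex is a direct summand of a flat module.

Finally, the elements $tx,ty,t\in\Lambda$ satisfy $(tx)^2+(ty)^2+t^2=0$. Suppose that $\Lambda$ is ind-smooth over $\RR$. Then this solution comes from a solution $(u,v,w)$ in a smooth $\RR$-algebra $B\to\Lambda$. As $\Lambda$ is a domain, we may take $B$ to be a domain. It has a real point $B\to\Lambda\to\RR$, so it embeds in a power series ring over $\RR$. There, $u^2+v^2+w^2=0$ forces $w=0$, as one sees from the terms of lowest degree. This contradicts $t\ne0$. So $\Lambda$ is not ind-smooth over $\RR$, and hence not over $\OO$.
\end{proof}

In this example $\RR\to\Lambda$ is flat and pointwise regular. The space $\Spec\Lambda$ is the union of a point and an affine curve over a field, so it is Noetherian. Only the maximal ideal of that one point fails to be finitely generated in its local ring.

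The second example is a connected ring that is locally a domain but is not a domain. Such rings are well known; see \cite{roitman} and \cite[\texttt{0568}]{stacks}.

\begin{proof}[Proof of Theorem \ref{thm-examples}(\ref{e2})]
Let
\[
\Lambda=k[x_p\mid p\in\Q]\big/\bigl(x_p(1-x_q)\mid p<q\bigr).
\]
For $m\in\Q$, setting $x_p=0$ for $p<m$ and $x_p=1$ for $p>m$ gives the quotient $k[x_m]$.

Consider a local ring of $\Lambda$, and let $p<r<q$. One of $1-x_r$ and $x_r$ is a unit, so $x_p=0$ or $x_q=1$ in this local ring. Hence at most one variable $x_m$ differs from both $0$ and $1$. If there is none, the local ring is $k$. If there is one, the relations force $x_p=0$ for $p<m$ and $x_p=1$ for $p>m$, so the local ring is a localization of $k[x_m]$.

The ring presented by finitely many of the variables has a connected chain of lines as its spectrum. So $\Spec\Lambda$ is connected. Suppose that $\Lambda$ is ind-smooth. Then the relation $x_0(1-x_1)=0$ comes from a smooth $k$-algebra, which is a finite product of domains. By connectedness it comes from one of the factors. So $x_0=0$ or $x_1=1$ in $\Lambda$, which the quotients $k[x_0]$ and $k[x_1]$ rule out.
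\end{proof}

\end{document}
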